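\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}}
\def\Ent{{\rm Ent}}
\def\eps{\varepsilon}

\begin{document}

\title{Global solutions of the Boltzmann equation\\ by weak transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For the inhomogeneous Boltzmann equation on the 3D torus with large initial data, we show that a transport noise spread over sufficiently many modes yields, with high probability, a unique global strong solution which converges exponentially to equilibrium. The noise preserves mass, momentum, energy and entropy. For cut-off hard potentials with exponent $0<\gamma<1$ its intensity can be arbitrarily small; for hard spheres we need it to exceed a threshold. The proof uses a scaling limit towards the Boltzmann equation with spatial diffusion, which we solve globally. The same argument gives global solutions on the torus without any noise, for large data and large Knudsen number.
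\end{abstract}

\section{Introduction}

A dilute gas is described by its density $f(t,x,v)$ in phase space, which evolves by free transport and binary collisions. Collisions are quadratic in $f$ and local in $x$, while the conservation laws and the $H$-theorem control little more than the $L^1$ norm of $f$. For this reason it is not known whether strong solutions with large initial data exist for all times. In this paper we ask whether a random perturbation of the transport, which respects the conserved quantities and leaves the collisions unchanged, can rule out blow-up. We show that it can, with high probability, and in most cases with an arbitrarily small intensity (Theorem \ref{thm-main}).

Consider the Boltzmann equation on $\T^3\times\R^3$, where $\T^3=\R^3/\Z^3$:
\begin{equation}\label{BE}
\begin{cases}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\\
f|_{t=0}=f_0\geq 0.
\end{cases}
\end{equation}
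The collision operator $Q(f,g)=Q^+(f,g)-f\,Lg$ acts on the variable $v$ by
\[
Q^+(f,g)(v)=\int_{\R^3}\!\int_{\Sph^2}B\,f(v')g(v'_*)\,\d\sigma\,\d v_*,\qquad
Lg(v)=\int_{\R^3}\!\int_{\Sph^2}B\,g(v_*)\,\d\sigma\,\d v_*,
\]
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\quad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\quad
B=|v-v_*|^\gamma\, b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big).
\]
We take $b$ even, which is no restriction for \eqref{BE} and makes $Q^+$ symmetric.

Galeati \cite{Gal} discovered that, when a transport noise is spread over more and more modes, its martingale part vanishes weakly while its It\^o corrector survives as a Laplacian. Flandoli and Luo \cite{FL} used this to control the vorticity in the 3D Navier--Stokes equations. Flandoli, Galeati and Luo \cite{FGL} turned it into a general principle for parabolic equations: if the limit equation with the additional Laplacian has global solutions, then the stochastic equation has long-lived ones with high probability. See \cite{Agr} for recent progress on the velocity form of the Navier--Stokes equations. We take this principle from \cite{FGL} and apply it to \eqref{BE}.

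Before describing the noise and the results in Section \ref{subsec-main}, we list the collision kernels that we have in mind and recall what is known for them.

\subsection{Some examples}

The first example is the gas of hard spheres, for which $\gamma=1$ and $b$ is constant. The second is a gas of molecules repelling each other with a force $r^{-s}$, $s>5$. Here $\gamma=(s-5)/(s-1)\in(0,1)$, and we truncate the angular singularity of $b$. The third is the variable hard sphere model of rarefied gas dynamics, with $b$ constant and $\gamma\in(0,1)$.

For large data, DiPerna and Lions \cite{DL} constructed global renormalized solutions, but their theory gives neither uniqueness nor conservation of energy. Strong solutions exist for short times \cite{KS}. They are known to be global for data which are close to a Maxwellian \cite{Uka,GMM}, close to it in an integral sense though of large amplitude \cite{DHWY}, or close to a spatially homogeneous state \cite{AEP,GMM}. They are also global near vacuum in the whole space \cite{IS}. This last result relies on the escape of the gas to infinity and does not apply on the torus, where collisions never stop. We refer to \cite{CIP,Vil} for surveys.

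In the stochastic setting, Punshon-Smith and Smith \cite{PS} obtained renormalized martingale solutions for the Boltzmann equation with a random force field. Lions, Perthame and Souganidis \cite{LPS} proved averaging lemmas for kinetic equations in which, as in our model, the noise moves the positions by an amount depending on the velocity. We are not aware of an earlier result giving global strong solutions for general large data with the collision operator above, with or without noise.

\subsection{The model, hypotheses and main results}\label{subsec-main}

Let $\{\beta^k,\tilde\beta^k:k\in\Z^3\}$ be independent standard Brownian motions in $\R^3$. Let $\nu>0$, and let $\theta=\{\theta_k\}_{k\in\Z^3}$ be a finitely supported real sequence with $\|\theta\|_{\ell^2}=1$. We set
\[
W_t(v)=\sqrt{2\nu}\sum_k\theta_k\big[\cos(k\cdot v)\,\beta^k_t+\sin(k\cdot v)\,\tilde\beta^k_t\big].
\]
For each $v$ this is a Brownian motion with variance $2\nu t$ in each coordinate, and
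\begin{equation}\label{covariation}
\big[W^i(v),W^j(w)\big]_t=2\nu t\,\delta_{ij}\,c_\theta(v-w),\qquad c_\theta(z)=\sum_k\theta_k^2\cos(k\cdot z).
\end{equation}
We study the Stratonovich equation
\begin{equation}\label{SBE}
\begin{cases}
\d f+v\cdot\nabla_xf\,\d t+\nabla_xf\cdot\circ\,\d W_t(v)=Q(f,f)\,\d t,\\
f|_{t=0}=f_0.
\end{cases}
\end{equation}
Thus, between collisions, a particle keeps its velocity $v$ and moves by $\d x=v\,\d t+\d W_t(v)$. The propagator of the collisionless equation is
\[
(U_{t,s}g)(x,v)=g\big(x-(t-s)v-W_t(v)+W_s(v),\,v\big).
\]
It is a smooth volume preserving shear of phase space, and it preserves the total mass, momentum, energy and entropy of $g$.

\begin{remark}
The It\^o form of \eqref{SBE} contains the term $\nu\Delta_xf$. For fixed $\theta$ this term neither smooths nor dissipates, since $U_{t,s}$ is an isometry of all the spaces used below. As in \cite{Gal,FGL}, it takes effect when $\|\theta\|_{\ell^\infty}\to0$, and the limit equation is
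\begin{equation}\label{VBE}
\partial_tF+v\cdot\nabla_xF=\nu\Delta_xF+Q(F,F),\qquad F|_{t=0}=f_0.
\end{equation}
Equations of this kind have been proposed on physical grounds, see \cite{Abr}. We write $P_t=e^{t(\nu\Delta_x-v\cdot\nabla_x)}$, so that $\E\,U_{t,s}=P_{t-s}$.
\end{remark}

We now introduce the function spaces. Let $\<v\>=(1+|v|^2)^{1/2}$ and $m_a(v)=\exp(a\<v\>^{3/2})$. For a function $f(x,v)$ we put $\bar f=\int_{\T^3}f\,\d x$ and
\[
[f](v)=\|f(\cdot,v)\|_{H^2(\T^3)},\qquad \|f\|_{a,p}=\big\|m_a[f]\big\|_{L^p(\R^3)},\qquad \|f\|_a=\|f\|_{a,1}+\|f\|_{a,2}.
\]
The Banach space with norm $\|\cdot\|_a$ is denoted by $X_a$. Functions of $v$ alone are regarded as constant in $x$. We write $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and $\lesssim$ stands for an inequality up to a constant.

\begin{definition}
A (strong) solution of \eqref{SBE} on $[0,T]$ is a function $f\in C([0,T];X_a)$, for some $a>0$, such that
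\begin{equation}\label{mild}
f(t)=U_{t,0}f_0+\int_0^tU_{t,s}Q(f,f)(s)\,\d s,\qquad t\in[0,T].
\end{equation}
Solutions of \eqref{VBE} are defined in the same way, with $P_{t-s}$ in place of $U_{t,s}$.
\end{definition}

This definition is pathwise. By Lemma \ref{lem-local} there is a unique maximal solution, which is nonnegative and conserves mass, momentum and energy. It is adapted, being constructed by Picard iteration. We denote its lifetime by $\tau=\tau(f_0,\nu,\theta)$.

\begin{hypothesis}
\begin{itemize}
\item[\rm(H1)] {\rm(Kernel)} $0<\gamma\leq1$, and $b$ is measurable with $0<b_0\leq b\leq b_1<\infty$.
\item[\rm(H2)] {\rm(Data)} The numbers $a_0>0$ and $R>0$ are arbitrary, and
\[
\mathcal K=\Big\{f_0\geq0:\ \|f_0\|_{a_0}\leq R,\ \iint f_0\,(1,v,|v|^2)\,\d x\,\d v=(1,0,3)\Big\}.
\]
\item[\rm(H3)] {\rm(Intensity)} Either $\gamma<1$ and $\nu>0$ is arbitrary, or $\gamma=1$ and $\nu\geq C_*(1+R)^{1/2}$, where $C_*$ is a large constant depending only on $b_1$.
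\end{itemize}
\end{hypothesis}

\begin{remark}\label{rem-normalization}
The data may contain vacuum, and need not be close to a Maxwellian or to a homogeneous state. The normalization in (H2) is only for convenience. Any nonzero datum can be normalized by a Galilean transformation and a change of units. This multiplies $b$ and $\nu$ by constants and dilates $c_\theta$, which does not affect the proofs.
\end{remark}

Our main result is the following.

\begin{theorem}\label{thm-main}
Assume (H1)--(H3). There are $a,c>0$ with the following property. For every $\eps>0$ there exist $\delta>0$ and $C<\infty$ such that, whenever $\|\theta\|_{\ell^\infty}\leq\delta$,
\[
\P\Big(\tau(f_0,\nu,\theta)=\infty\ \text{ and }\ \|f(t)-M\|_a\leq Ce^{-ct}\text{ for all }t\geq0\Big)\geq1-\eps\qquad\forall\,f_0\in\mathcal K.
\]
\end{theorem}

In \cite{FL,FGL} the intensity is chosen large in order to solve the limit equation. Here this is unnecessary when $\gamma<1$, because of the next result.

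\begin{theorem}\label{thm-limit}
Assume (H1)--(H3). For every $f_0\in\mathcal K$, equation \eqref{VBE} has a unique global solution $F$. There is $a\in(0,a_0]$ such that
\[
\sup_{f_0\in\mathcal K}\,\sup_{t\geq0}\|F(t)\|_a<\infty,\qquad \lim_{t\to\infty}\,\sup_{f_0\in\mathcal K}\|F(t)-M\|_{a,1}=0.
\]
\end{theorem}

The noise acts by decorrelating the positions of particles with different velocities. Fast free transport does the same, and this gives a deterministic result. In it, $\kappa$ is the Knudsen number and time is measured in mean free times.

\begin{theorem}\label{thm-knudsen}
Assume (H1) and (H2). There are $\kappa_0,a,c,C>0$ such that, for all $\kappa\geq\kappa_0$ and $f_0\in\mathcal K$, the equation
\begin{equation}\label{KBE}
\partial_tf+\kappa\,v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
has a unique global solution, and $\|f(t)-M\|_a\leq Ce^{-ct}$ for all $t\geq 0$.
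\end{theorem}

If $f$ solves \eqref{KBE}, then $\kappa^{-1}f(t/\kappa,x,v)$ solves \eqref{BE}. Hence, for every nonnegative $g\in X_{a_0}$, the datum $\eps g$ generates a global solution of \eqref{BE} once $\eps$ is small enough, depending on $g$. This is a periodic counterpart of \cite{IS}, and it includes hard spheres.

We close this section with a remark on the limits of these results and on the origin of the ideas.

\begin{remark}
\begin{itemize}
\item[\rm(i)] We do not solve the deterministic problem \eqref{BE} for arbitrary data at a fixed Knudsen number. We also do not treat noises whose coefficients depend on $x$, such as the one in \cite{FGL}.
\item[\rm(ii)] Hard spheres with small $\nu$ are left open. In the whole space, \eqref{VBE} is invariant under $F\mapsto\mu^{-1-\gamma}F(\mu^2t,\mu x,v/\mu)$, which multiplies the energy by $\mu^{1-\gamma}$. Thus $\gamma=1$ is the energy critical case.
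\item[\rm(iii)] In \cite{FGL} the deterministic dissipation gives the compactness needed to pass to the limit in the nonlinearity. Equation \eqref{SBE} has no such term. We compare $f$ instead with the solution of a linear stochastic equation whose expectation is $F$, and we use the smoothing property of $Q^+$ due to Lions \cite{Lio} and Wennberg \cite{Wen}.
\item[\rm(iv)] The first step towards Theorem \ref{thm-limit} uses that all velocities diffuse at the same rate, a device familiar from reaction--diffusion systems \cite{Pie}. Following a known global solution until the linearized theory takes over is the scheme of \cite{AEP}, and also of \cite{FL,FGL}. Other borrowed tools are credited where they appear.
\end{itemize}
\end{remark}

Section \ref{sec-limit} contains the estimates on $Q$ and the proof of Theorem \ref{thm-limit}. Theorem \ref{thm-main} is proved in Section \ref{sec-main}. In the appendix we consider the regime $\kappa\to\infty$, in which the limit is spatially homogeneous, and prove Theorem \ref{thm-knudsen}.

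\section{Verifications for the collision operator and the limit equation}\label{sec-limit}

We shall use the following classical facts, valid under (H1); see \cite{CIP,Vil}, and \cite{Gra,BM} for the last one.
\begin{itemize}
\item[(a)] The map $(v,v_*,\sigma)\mapsto(v',v'_*,\frac{v-v_*}{|v-v_*|})$ is a measure preserving involution which leaves $B$ and $|v|^2+|v_*|^2$ unchanged. In particular $Q(g,g)$ is orthogonal to $1$, $v$ and $|v|^2$.
\item[(b)] A nonnegative $g$ with moments $(1,0,3)$ satisfies $g(v')g(v'_*)=g(v)g(v_*)$ a.e.\ if and only if $g=M$.
\item[(c)] (Carleman representation) With $E_{v,u}=\{w:(w-v)\cdot(u-v)=0\}$,
\[
Q^+(f,g)=\int_{\R^3}f(u)\,\mathcal R_ug\,\d u,\qquad \mathcal R_ug(v)=\frac4{|v-u|}\int_{E_{v,u}}b\,|w-u|^{\gamma-1}g(w)\,\d E(w),
\]
where $b$ is evaluated at the collision with $v'=u$ and $v'_*=w$.
\item[(d)] Let $\lambda=LM$ and $Kh=2Q^+(M,h)-M\,Lh$. Then $\lambda(v)\geq c_0\<v\>^\gamma$ for some $c_0>0$. The operator $K$ is bounded and self-adjoint on $L^2(M^{-1}\d v)$. The operator $K-\lambda$ vanishes on $\mathcal N={\rm span}\{M,v_iM,|v|^2M\}$, and is bounded above by a negative constant on $\mathcal N^\perp$.
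\end{itemize}

\subsection{The collision operator}

Since $H^2(\T^3)$ is an algebra, we have
\begin{equation}\label{majorant}
[Q^+(f,g)]\lesssim Q^+([f],[g]),\qquad [Lg]\lesssim\<v\>^\gamma\|g\|_{a,1}.
\end{equation}
It therefore suffices to estimate $Q^+$ on nonnegative functions $G,\Sigma$ of $v$. Let $Q^+_<(G,\Sigma)$ be the part of the integral $Q^+(G,\Sigma)$ in which the argument of $G$ is the slower of the two velocities. Then $Q^+(G,\Sigma)=Q^+_<(G,\Sigma)+Q^+_<(\Sigma,G)$. In this subsection the implicit constants depend on $B$ and, locally uniformly, on $a>0$.

The first lemma is a Povzner inequality with angular averaging, in the spirit of \cite{Bob}.

\begin{lemma}
There is an absolute constant $C$ such that, for $|v_*|\leq|v|$ and $a>0$,
\begin{equation}\label{povzner}
m_a(v')\leq m_a(v)m_{3a/4}(v_*),\qquad \int_{\Sph^2}m_a(v')\,\d\sigma\leq C\,\frac{m_a(v)m_{3a/4}(v_*)}{1+a\<v\>^{3/2}}.
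\end{equation}
Consequently,
\begin{equation}\label{L1-gain}
\big\|\<v\>^{1/2}Q^+_<(G,\Sigma)\big\|_{a,1}\lesssim\|G\|_{3a/4,1}\|\Sigma\|_{a,1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $e=\<v\>^2+\<v_*\>^2$. By concavity, $e^{3/4}\leq\<v\>^{3/2}+\frac34\<v_*\>^{3/2}$, which gives the first inequality. Next,
\[
|v'|^2=\tfrac12(|v|^2+|v_*|^2)+\tfrac12|v+v_*||v-v_*|\,s,
\]
where $s$ is uniformly distributed on $[-1,1]$ when $\sigma$ is uniform on $\Sph^2$. Hence $\<v'\>^2\leq ey$, where $y=(1+|s|)/2$ is uniform on $[\frac12,1]$. Using $y^{3/4}\leq1-\frac34(1-y)$, the average of $m_a(v')$ is at most $\exp(ae^{3/4})\min\{1,3/(ae^{3/4})\}$. This proves \eqref{povzner}. Finally, \eqref{L1-gain} follows from (a) and \eqref{povzner}, since $B\<v'\>^{1/2}\lesssim\<v\>^{3/2}$ when $|v_*|\leq|v|$.
\end{proof}

For the $L^2$ estimate we use (c). Write $v=u+sn$ with $s>0$ and $n\in\Sph^2$. Then $|v-u|^{-2}\d v=\d s\,\d n$ and $E_{v,u}=\{w:(w-u)\cdot n=s\}$. Since $\int_{\Sph^2}\delta(z\cdot n)\,\d n=2\pi/|z|$, for every measurable $\Psi\geq0$ we have
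\begin{equation}\label{planes}
\int_{\R^3}\frac{\d v}{|v-u|^2}\int_{E_{v,u}}\!\int_{E_{v,u}}\Psi(w,w')\,\d E(w)\,\d E(w')=\pi\iint\frac{\Psi(w,w')}{|w-w'|}\,\d w\,\d w'.
\end{equation}
This leads to the kernel
\[
J_u(w,w')=|w-u|^{\gamma-1}\,|w'-u|^{\gamma-1}\,|w-w'|^{-1}.
\]

\begin{lemma}\label{lem-kernel}
For every $\eps>0$ there is $A<\infty$ such that the following holds. If $\Sigma\geq 0$, $\|\Sigma\|_{L^1}+\|\Sigma\|_{L^2}\leq1$ and $0\leq\Psi(w,w')\leq\Sigma(w)\Sigma(w')$, then
\[
\sup_{u\in\R^3}\iint J_u\Psi\,\d w\,\d w'\leq\eps+A\iint_{|w-w'|\leq A}\Psi\,\d w\,\d w'.
\]
Consequently, for every $\eps>0$,
\begin{equation}\label{L2-gain}
\|Q^+(G,\Sigma)\|_{a,2}\leq\|G\|_{a,1}\big(\eps\|\Sigma\|_{a,2}+C_\eps\|\Sigma\|_{a,1}\big).
\end{equation}
The same bound holds for $Q^+_<(G,\Sigma)$ with $\|G\|_{3a/4,1}$ in place of $\|G\|_{a,1}$.
\end{lemma}

\begin{proof}
The region $|w-w'|>A$ contributes at most $A^{-1}\big(\int|w-u|^{\gamma-1}\Sigma\,\d w\big)^2\lesssim A^{-1}$.

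Put $\eta=\gamma/2$ and $\alpha=(1-\gamma)(1+\eta)$. By the Hardy--Littlewood--Sobolev inequality, the region $J_u>A$ contributes at most
\[
A^{-\eta}\iint J_u^{1+\eta}\,\Sigma(w)\Sigma(w')\,\d w\,\d w'\lesssim A^{-\eta}\big\||\cdot-u|^{-\alpha}\Sigma\big\|_{L^p}^2,\qquad\frac1p=\frac{5-\eta}6.
\]
The last norm is bounded. Indeed, outside the unit ball around $u$ we use $1<p<2$. Inside it we use H\"older's inequality with $\Sigma\in L^2$, noting that $|\cdot|^{-\alpha}\in L^{6/(2-\eta)}_{\rm loc}$ because $\alpha<1-\eta/2$.

On the remaining region $J_u\leq A$ and $|w-w'|\leq A$, so the first claim follows.

By \eqref{planes}, $\|\mathcal R_u\Sigma\|_{L^2}^2\lesssim\iint J_u\,\Sigma(w)\Sigma(w')\,\d w\,\d w'$. The first claim and Minkowski's inequality in $u$ give \eqref{L2-gain} without weights. The weights are then inserted by (a) and the first inequality in \eqref{povzner}.
\end{proof}

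Thus $Q^+$ is a bounded bilinear map on $X_a$. Since $\<v\>\exp(-s\<v\>^{3/2})\leq s^{-2/3}$, we also get
\begin{equation}\label{Q-bound}
\|Q(f,g)\|_{a'}\lesssim(a-a')^{-2/3}\|f\|_a\|g\|_a,\qquad a/2\leq a'<a.
\end{equation}
Both statements remain true if $H^2(\T^3)$ is replaced by $C^k(\T^3)$ in the definition of the norms.

In the next lemma, $U_{t,s}$ is the collisionless propagator of any of the equations \eqref{SBE}, \eqref{VBE}, \eqref{KBE}. For each $v$ it is a contraction on $H^2$ which preserves positivity and spatial averages. The constants do not depend on $U$.

\begin{lemma}\label{lem-local}
\begin{itemize}
\item[\rm(i)] If $\|f_0\|_a\leq R$, then \eqref{mild} has a solution with $\|f(t)\|_{a/2}\leq2R$ on an interval $[0,t_0]$, where $t_0=t_0(a,R)\in(0,1]$. Solutions are unique, conserve mass, momentum and energy, and are nonnegative if $f_0\geq0$.
\item[\rm(ii)] Given $a,T,R$, there is $C$ with the following property. Suppose that $f^\sharp\in C([0,T];X_a)$ satisfies $\sup_t\|f^\sharp(t)\|_a\leq R$ and
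\[
f^\sharp(t)=U_{t,0}f_0+\int_0^tU_{t,s}\big(Q(f^\sharp,f^\sharp)-\mathcal E\big)(s)\,\d s,\qquad \zeta:=\int_0^T\|\mathcal E\|_a\,\d s\leq\frac1C.
\]
Then the solution $f$ of \eqref{mild} exists on $[0,T]$, and $\sup_t\|f(t)-f^\sharp(t)\|_{a/2}\leq C\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a(t)=a(1-t/(2T))$. By \eqref{Q-bound},
\begin{equation}\label{volterra}
\Big\|\int_0^tU_{t,s}Q(f,g)(s)\,\d s\Big\|_{a(t)}\leq C_{a,T}\int_0^t(t-s)^{-2/3}\|f(s)\|_{a(s)}\|g(s)\|_{a(s)}\,\d s.
\end{equation}
The singularity is integrable, so local existence and uniqueness follow from the contraction principle. The conservation laws follow from (a).

For positivity, choose $\Lambda(v)=C\<v\>\geq\sup_{t,x}|Lf|$. Rewrite \eqref{mild} with the propagator $e^{-\Lambda(t-s)}U_{t,s}$ and the source $(\Lambda-Lf)f+Q^+(f,f)$. Then $n(t,v)=\sup_x\max\{-f(t,x,v),0\}$ satisfies
\[
n(t)\lesssim\int_0^t\big(\<v\>n+Q^+([f],n)\big)(s)\,\d s.
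\]
Estimating as in \eqref{volterra} gives $n=0$.

For (ii), we solve the equation for $f-f^\sharp$ in the norm $\sup_te^{-\Lambda t}\|\cdot\|_{a(t)}$, where $\Lambda$ is now a constant such that $C_{a,T}(2R+2)\int_0^\infty s^{-2/3}e^{-\Lambda s}\,\d s\leq\frac12$. If $2\zeta e^{\Lambda T}\leq1$, then by \eqref{volterra} the fixed point map is a contraction of the ball of radius $2\zeta$.
\end{proof}

\subsection{Global bounds for the limit equation}

We assume (H1)--(H3). Let $F$ be the maximal solution of \eqref{VBE} with $f_0\in\mathc K$, defined on $[0,T_*)$. By Lemma \ref{lem-local}, $\|F(t)\|_{a_0/2}\leq2R$ on $[0,t_0]$, so we only need estimates for $t\geq t_0$. The implicit constants may depend on $B,\nu,a_0,R$, but not on $f_0$ or on $t<T_*$. We write
\[
N_{s,p}(t)=\int_{\R^3}\<v\>^s\|F(t,\cdot,v)\|_{L^p_x}\,\d v,\qquad G(t,v)=\|F(t,\cdot,v)\|_{L^\infty_x}.
\]
The conservation laws give $N_{2,1}=4$. Hence, by H\"older's inequality in both variables,
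\begin{equation}\label{interp}
N_{s,q}\leq4N_{0,p}^{1-s/2},\qquad\frac1q=\Big(1-\frac s2\Big)\frac1p+\frac s2,\quad 0\leq s\leq2.
\end{equation}
Since $F\geq0$, we may drop the loss term in Duhamel's formula:
\begin{equation}\label{duhamel}
F(t)\leq P_hF(t-h)+\int_0^hP_s\,Q^+(F,F)(t-s)\,\d s,\qquad0<h\leq t.
\end{equation}
We also recall that $\|P_s\|_{L^r_x\to L^p_x}\leq C\min\{1,\nu s\}^{-\frac32(\frac1r-\frac1p)}$ for $r\leq p$, uniformly in $v$.

\begin{proposition}\label{prop-sup}
We have $N_{1/4,\infty}(t)\lesssim1$.
\end{proposition}

\begin{proof}
\textbf{Step 1} (the density). Collisions do not appear in the equation for $\rho=\int F\,\d v$:
\[
\partial_t\rho-\nu\Delta\rho=-{\rm div}\,j,\qquad j=\int vF\,\d v.
\]
Since $|j|^2\leq\rho\int|v|^2F\,\d v$, we have $\|j\|_{L^r}\leq(3\|\rho\|_{L^p})^{1/2}$ for $\frac1r=\frac12+\frac1{2p}$. Duhamel's formula on $[t-t_0,t]$, together with $\|\rho\|_{L^1}=1$, gives
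\[
\|\rho(t)\|_{L^p}\lesssim1+\int_0^{t_0}s^{-\frac12-\frac34(1-\frac1p)}\,\|\rho(t-s)\|_{L^p}^{1/2}\,\d s.
\]
The kernel is integrable if $p<3$, and the right-hand side is sublinear. Thus $\|\rho(t)\|_{L^p}\lesssim1$ for every $p\in[1,3)$.

\textbf{Step 2} (the bound $N_{0,\infty}\lesssim1$ for $\gamma<1$). Define $q(p)$ by $\frac1{q(p)}=(1-\frac\gamma2)\frac1p+\frac\gamma2$. Since $\frac13+\frac1{q(3)}=\frac{2+\gamma}3<1$, we can fix $p_0<3$ with $\frac1{p_0}+\frac1{q(p_0)}\leq1$. Then
\[
\eta:=\frac12\Big(\frac23-\frac1{q(p_0)}\Big)>0.
\]
By Step 1 and H\"older's inequality, $\int\<v\>^\gamma F\,\d v$ is bounded in $L^{q(p_0)}_x$. Hence
\[
\|Q^+(F,F)\|_{L^1_{x,v}}\lesssim\int_{\T^3}\rho\,\Big(\int\<v\>^\gamma F\,\d v\Big)\d x\lesssim1.
\]
As $\frac32(1-\frac1{p_0})<1$, inequality \eqref{duhamel} with $h=t_0$ gives $N_{0,p_0}\lesssim1$.

Suppose now that $N_{0,p}\lesssim1$ for some $p\geq p_0$, and put $\frac1r=\frac1p+\frac1{q(p)}\leq1$. By (a), the inequalities of Minkowski and H\"older, and \eqref{interp},
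\[
\|Q^+(F,F)\|_{L^1_vL^r_x}\lesssim N_{0,p}\,N_{\gamma,q(p)}\lesssim1.
\]
Let $\frac1{\tilde p}=\max\{0,\frac1p-\eta\}$. Then $\frac1r-\frac1{\tilde p}<\frac23$, and \eqref{duhamel} gives $N_{0,\tilde p}\lesssim1$. After finitely many repetitions we reach $\tilde p=\infty$.

\textbf{Step 3} (the same bound for $\gamma=1$). In this step the constants depend only on $b_1$. By \eqref{interp}, $\|Q^+(F,F)\|_{L^1_vL^2_x}\leq CN_{0,\infty}^{3/2}$. Apply \eqref{duhamel} with $h=\min\{t,1/\nu\}$. Its first term is bounded in $L^1_vL^\infty_x$ by $CR$ if $h=t$, and by $CN_{0,1}=C$ otherwise. Hence
\[
N_{0,\infty}(t)\leq C_1(1+R)+C_2\,\nu^{-1}\sup_{s\leq t}N_{0,\infty}(s)^{3/2}.
\]
If $C_*$ in (H3) is large enough, a continuity argument gives $N_{0,\infty}\leq2C_1(1+R)$.

\textbf{Step 4} (the weight). Let $\frac1r=\frac12(\gamma+\frac14)<\frac23$. By \eqref{interp},
\[
\|\<v\>^{1/4}Q^+(F,F)\|_{L^1_vL^r_x}\lesssim N_{0,\infty}\,N_{\gamma+1/4,r}\lesssim1.
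\]
Since $N_{1/4,1}\leq4$, one more application of \eqref{duhamel} finishes the proof.
\end{proof}

Next we record the $H$-theorem. Let $\Ent(F)=\iint F\log F\,\d x\,\d v$ and, with the usual abbreviations $g'=g(v')$ and so on,
\begin{gather*}
D(g)=\frac14\iiint B\,(g'g'_*-gg_*)\log\frac{g'g'_*}{gg_*}\,\d\sigma\,\d v\,\d v_*,\\
\mathcal D(F)=\nu\iint\frac{|\nabla_xF|^2}F\,\d x\,\d v+\int D(F(x,\cdot))\,\d x.
\end{gather*}
Then, for $s\leq t$,
\begin{equation}\label{H-thm}
\Ent(F(t))+\int_s^t\mathcal D(F(r))\,\d r\leq\Ent(F(s)),\qquad \Ent(M)\leq\Ent(F(t))\lesssim1.
\end{equation}
To justify this, compute the entropy balance for $F^\eta=F+\eta M$. We have $|\log F^\eta|\lesssim|\log\eta|+\<v\>^2+F^\eta$, and $Q(F^\eta,F^\eta)-Q(F,F)=O(\eta)$ in some $X_a$. So the balance holds up to an error $O(\eta|\log\eta|)$, and we let $\eta\to0$ using Fatou's lemma.

\begin{lemma}\label{lem-lower}
There is $c_1>0$ such that $LF(t,x,w)\geq c_1\<w\>^\gamma$ for all $t\geq t_0$, $x\in\T^3$ and $w\in\R^3$.
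\end{lemma}

\begin{proof}
Fix $|v|\leq3$, and let $Y_s=x-sv+\sqrt{2\nu}\,\beta_s$ on $\T^3$, where $\beta$ is an auxiliary Brownian motion. Dropping the gain term in the Feynman--Kac formula, we get
\[
F(t,x,v)\geq\E\Big[F(t-t_0,Y_{t_0},v)\exp\Big(-\int_0^{t_0}LF(t-s,Y_s,v)\,\d s\Big)\Big].
\]
The density of $Y_{t_0}$ is bounded above and below by positive constants. Conditionally on $Y_{t_0}$, the density of $Y_s$ has $L^2$ norm $\lesssim\min\{s,t_0-s\}^{-3/4}$. Moreover $\|LF(\cdot,v)\|_{L^2_x}\lesssim N_{\gamma,2/\gamma}\lesssim1$, by \eqref{interp} and Proposition \ref{prop-sup}. Thus the conditional expectation of the integral in the exponent is bounded, and Jensen's inequality gives
\[
F(t,x,v)\gtrsim\bar F(t-t_0,v),\qquad|v|\leq3.
\]
By Chebyshev's inequality, $\bar F$ gives mass at least $2/3$ to $\{|v|\leq3\}$. By the bounds on entropy and energy, there is $r\gtrsim1$ such that every ball of radius $r$ has $\bar F$-mass at most $1/3$. Hence $LF(t,x,w)\gtrsim\max\{r,|w|-3\}^\gamma$.
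\end{proof}

\begin{proposition}\label{prop-global}
We have $T_*=\infty$. There is $a_1>0$ such that $\|F(t)\|_{a_1}\lesssim1$ for $t\geq0$, and
\begin{equation}\label{C3}
\int m_{a_1}(v)\,\|F(t,\cdot,v)\|_{C^3(\T^3)}\,\d v\lesssim1,\qquad t\geq t_0.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1} (finiteness). We first check that $G$ is bounded in $X_{a_0}$ on each interval $[0,T]$ with $T<T_*$. By the definition of a solution, it is bounded in some $X_a$. By \eqref{duhamel},
\[
G(t)\leq G(0)+\int_0^t\mathcal A_sG(s)\,\d s,\qquad\mathcal A_s\Sigma:=2Q^+_<(G(s),\Sigma).
\]
By \eqref{L1-gain} and Lemma \ref{lem-kernel}, the positive operators $\mathcal A_s$ are uniformly bounded on $X_a$ and on $X_{a'}$, where $a'=\min\{4a/3,a_0\}$. Iterate the inequality $n$ times. As $n\to\infty$ the remainder tends to zero in $X_a$, and the series converges in $X_{a'}$. So $G$ is bounded in $X_{a'}$, and we reach $a_0$ in finitely many steps. By interpolation, $G$ is continuous in time with values in $X_a$ for every $a<a_0$.

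\textbf{Step 2} (exponential moments). By Lemma \ref{lem-lower} and the maximum principle,
\begin{equation}\label{subsolution}
\partial_tG+c_1\<v\>^\gamma G\leq Q^+(G,G),\qquad t>t_0,
\end{equation}
in the sense of distributions in $t$, for a.e.\ $v$. Let $a\leq a_0/4$ be small, and put
\[
V=a^{-2/3},\qquad I(t)=\int_{\<v\>\geq V}m_aG(t)\,\d v.
\]
The constants in this step do not depend on $a$. As long as $I\leq1$, Proposition \ref{prop-sup} gives $\int m_aG\,\d v\lesssim1$. If $\<v'\>\geq V$ and $|v_*|\leq|v|$, then $\<v\>\geq V/2$. Therefore, by (a) and \eqref{povzner},
\[
\int_{\<v\>\geq V}m_aQ^+(G,G)\,\d v\leq C_1\int_{\<v\>\geq V/2}\frac{\<v\>^\gamma m_aG}{1+a\<v\>^{3/2}}\,\d v.
\]
Let $A=\max\{1,2C_1/c_1\}$. The region $a\<v\>^{3/2}\geq A$ is absorbed by one half of the damping term in \eqref{subsolution}. On the remaining region $\<v\>^\gamma m_a\lesssim V^\gamma$, and $\int_{\<v\>\geq V/2}G\,\d v\lesssim V^{-1/4}$ by Proposition \ref{prop-sup}. We obtain
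\[
I'+\frac{c_1}2V^\gamma I\leq C_2V^{\gamma-1/4},\qquad\text{hence}\qquad I(t)\leq\max\Big\{I(t_0),\frac{2C_2}{c_1}V^{-1/4}\Big\}.
\]
Since $\|F(t_0)\|_{a_0/2}\leq2R$, we can fix $a$, independently of $f_0$, so that this maximum is at most $1/2$. By continuity, $I\leq1/2$ on $[t_0,T_*)$. Thus $\|G(t)\|_{a,1}\lesssim1$.

\textbf{Step 3} (the $L^2$ bound). By \eqref{subsolution}, \eqref{L2-gain} and Step 2,
\[
\|G(t)\|_{a,2}\leq\|G(t_0)\|_{a,2}+C\eps\sup_{t_0\leq s\leq t}\|G(s)\|_{a,2}+C_\eps.
\]
The supremum is finite by Step 1. Choosing $\eps$ small gives $\|G(t)\|_a\lesssim1$.

\textbf{Step 4} (regularity in $x$). We have bounded $F$ in the analogue of $X_a$ built on $C^0(\T^3)$. Use Duhamel's formula on intervals of length $t_0/3$, the bound $\|P_s\|_{C^k\to C^{k+1}}\lesssim s^{-1/2}$ for $s\leq1$, and \eqref{Q-bound} for $C^k$. For $k=1,2,3$ in turn, this bounds $F(t)$ in the analogue of $X_{a/2^k}$ built on $C^k(\T^3)$, for $t\geq kt_0/3$. The stated estimates follow with $a_1=a/8$, and Lemma \ref{lem-local} then gives $T_*=\infty$.
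\end{proof}

\subsection{Convergence to equilibrium}

\begin{lemma}\label{lem-rigidity}
Let $F_n\geq0$ be bounded in some $X_a$ and normalized as in (H2). If $\mathcal D(F_n)\to0$, then $\Ent(F_n)\to\Ent(M)$.
\end{lemma}

\begin{proof}
By Vitali's theorem it suffices to prove that $F_n\to M$ in $L^1_{x,v}$. The Poincar\'e and Cauchy--Schwarz inequalities give $\|F_n-\bar F_n\|_{L^1_{x,v}}\lesssim\mathcal D(F_n)^{1/2}$. So there are points $x_n$ such that $g_n=F_n(x_n,\cdot)$ satisfies $D(g_n)\to0$ and $\|g_n-\bar F_n\|_{L^1}\to0$. The sequence $g_n$ is bounded in $X_a$, and we must show that $g_n\to M$ in $L^1$.

Since $b\geq b_0$, we may take $b\equiv1$ in the rest of this proof. From the inequality $(y-z)\log(y/z)\geq(y-z)^2/(y+z)$ we get
\begin{equation}\label{balance}
\iiint B\,|g_n'g_{n*}'-g_ng_{n*}|\,\d\sigma\,\d v\,\d v_*\to0.
\end{equation}
If $g_n\rightharpoonup g$ in $L^2$ along a subsequence, then $g_n\otimes g_n\rightharpoonup g\otimes g$. By \eqref{balance} and (b), $g=M$. Hence $h_n=g_n-M$ tends to zero weakly in $L^2$.

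By \eqref{planes},
\[
\|\mathcal R_uh_n\|_{L^2}^2=16\pi\iint J_u(w,w')\,h_n(w)h_n(w')\,\d w\,\d w'.
\]
This is bounded uniformly in $u$ and $n$, and it tends to zero for each $u$. Indeed, the region $J_u>A$ contributes little for large $A$, by the proof of Lemma \ref{lem-kernel}. On the complement the kernel is bounded, and we use the weak convergence and the uniform tails of $h_n\otimes h_n$. By dominated convergence,
\[
\|Q^+(g_n+M,h_n)\|_{L^2}\leq\|g_n+M\|_{a,2}\Big(\int m_a(u)^{-2}\|\mathcal R_uh_n\|_{L^2}^2\,\d u\Big)^{1/2}\to0.
\]
That is, $Q^+(g_n,g_n)\to Q^+(M,M)=M\,LM$. By \eqref{balance}, $g_n\,Lg_n\to M\,LM$ in $L^1_{\rm loc}$. Since $Lg_n\to LM>0$ locally uniformly, we obtain $g_n\to M$ in $L^1_{\rm loc}$, and hence in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Global existence and the uniform bound are contained in Proposition \ref{prop-global}. Fix $\eps>0$. By Lemma \ref{lem-rigidity} there is $\eta>0$, independent of $f_0$ and $t$, such that $\mathcal D(F(t))\leq\eta$ implies $\Ent(F(t))-\Ent(M)\leq\eps$. By \eqref{H-thm} this happens at some time $t\lesssim1/\eta$, and the entropy does not increase afterwards. Pinsker's inequality shows that $F(t)\to M$ in $L^1_{x,v}$, uniformly on $\mathcal K$.

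Finally, $\|\cdot\|_{H^2}\lesssim\|\cdot\|_{L^1}^\vartheta\|\cdot\|_{C^3}^{1-\vartheta}$ for some $\vartheta\in(0,1)$. H\"older's inequality in $v$ and \eqref{C3} give the convergence in $\|\cdot\|_{a,1}$ with $a=(1-\vartheta)a_1$.
\end{proof}

We also need the linearization of \eqref{VBE} at $M$, namely
\[
\partial_th+v\cdot\nabla_xh=\nu\Delta_xh-\lambda h+Kh.
\]
Since $K$ is bounded on $X_a$, this equation defines a semigroup $S(t)$ on $X_a$. Let $\Pi h$ be the element of $\mathcal N$ with the same total mass, momentum and energy as $h$. Then $\Pi S(t)=S(t)\Pi=\Pi$. The next proof is an instance of the factorization method of \cite{GMM}.

\begin{lemma}\label{lem-linear}
For all $a,\nu>0$ there are $C,c>0$ such that $\|S(t)h\|_a\leq Ce^{-ct}\|h\|_a$ whenever $\Pi h=0$.
\end{lemma}

\begin{proof}
Let $\mathcal Y=L^2(M^{-1}\d v;H^2(\T^3))$, which embeds in $X_a$. On $\mathcal Y$, the operator $(1-\Pi)S(t)$ decays exponentially. This is the energy estimate: we use (d) for the zero Fourier mode in $x$, and $K-\lambda\leq0$ together with the Laplacian for the other modes.

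Write $K=K_1+K_2$ with $K_1=\mathbf 1_{\{|v|\leq V\}}K$. Then $K_1$ is bounded from $X_a$ to $\mathcal Y$. By \eqref{L1-gain} and \eqref{L2-gain},
\[
\|K_2h\|_{a,1}\leq C_1V^{-1/2}\|h\|_{a,1},\qquad\|K_2h\|_{a,2}\leq\frac{c_0}2\|h\|_{a,2}+C_2\|h\|_{a,1},
\]
with $C_1,C_2$ independent of $V$. Choose $V$ so that $C_1V^{-1/2}\leq c_0/4$. In the equivalent norm $\|\cdot\|_{a,1}+\frac{c_0}{4C_2}\|\cdot\|_{a,2}$, the operator $K_2$ has norm at most $c_0/2$, while $e^{-\lambda t}P_t$ has norm at most $e^{-c_0t}$. So the semigroup $S_2(t)$, defined with $K_2$ in place of $K$, decays exponentially on $X_a$. We conclude by applying $1-\Pi$ to
\[
S(t)=S_2(t)+\int_0^tS(t-s)K_1S_2(s)\,\d s.\qedhere
\]
\end{proof}

\section{Proof of the main result}\label{sec-main}

As $\|\theta\|_{\ell^\infty}\to0$, the solution of \eqref{SBE} does not converge strongly to $F$: for each fixed $v$ it remains random. We first show that such fluctuations have little effect on $Q^+$ and $L$.

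We say that a deterministic function $\Sigma(v)$ is a \emph{majorant} of a process $r$ on $[0,T]$ if, almost surely, $[r(t)]\leq\Sigma$ for all $t\leq T$. For such a process we put
\[
\Psi_r(w,w')=\frac{m_a(w)m_a(w')}T\,\Big|\E\int_0^T\big\<r(t,\cdot,w),r(t,\cdot,w')\big\>_{H^2}\,\d t\Big|,\qquad \mathcal C_A(r)=\iint_{|w-w'|\leq A}\Psi_r.
\]

\begin{lemma}\label{lem-average}
Given $a,T,\eps>0$, there is $A<\infty$ such that the following holds. If the processes $g$ and $r$ have majorants $G$ and $\Sigma$ with $\|\<v\>G\|_a\leq1$ and $\|\Sigma\|_a\leq1$, then
\[
\E\int_0^T\big(\|Q^+(g,r)\|_a^2+\|g\,Lr\|_a^2\big)\,\d t\leq\eps+A\,\mathcal C_A(r).
\]
\end{lemma}

\begin{proof}
Let $\Xi=\sup_u\iint J_u\Psi_r$. Expand the square $[\mathcal R_ur](v)^2$ as a double integral over $E_{v,u}$, and move $\E\int_0^T\d t$ inside it. For $w\in E_{v,u}$ we have $m_a(v)\leq m_a(u)m_a(w)$. So \eqref{planes} gives
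\[
\E\int_0^T\|\mathcal R_ur\|_{a,2}^2\,\d t\lesssim m_a(u)^2\,\Xi.
\]
By (c), $\|Q^+(g,r)\|_{a,2}\lesssim\int G(u)\|\mathcal R_ur\|_{a,2}\,\d u$. Minkowski's inequality yields
\[
\E\int_0^T\|Q^+(g,r)\|_{a,2}^2\,\d t\lesssim\Xi.
\]
For the $L^1$ norm, we split the velocities at $|v|=V\geq1$ and use \eqref{L1-gain}:
\[
\|Q^+(g,r)\|_{a,1}\lesssim V^{3/2}\|Q^+(g,r)\|_{a,2}+V^{-1/2}.
\]
For the loss term, note that $\<w\>\<w'\>\lesssim m_a(w)m_a(w')J_0(w,w')$. Expanding the square again, we find $\E\int_0^T[Lr](v)^2\,\d t\lesssim\<v\>^2\,\Xi$ for every $v$. By Minkowski's inequality in $v$, $\E\int_0^T\|g\,Lr\|_a^2\,\d t\lesssim\Xi$.

Altogether, the left-hand side in the statement is $\lesssim V^{-1}+V^3\,\Xi$. Choose $V$ large, and then estimate $\Xi$ by Lemma \ref{lem-kernel}. That lemma applies because $\Psi_r\leq(m_a\Sigma)\otimes(m_a\Sigma)$.
\end{proof}

The next lemma plays the role of the martingale estimate in \cite{FGL}. Its first step is Gebelein's inequality \cite{Geb}, of which we recall the martingale proof.

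\begin{lemma}\label{lem-decor}
Let $r$ have the majorant $\Sigma$. Assume that $r(t,\cdot,v)$ has zero expectation and depends only on the path $W(v)$, for each $t$ and a.e.\ $v$. Then
\[
\mathcal C_A(r)\leq C_A\|\theta\|_{\ell^\infty}\|\Sigma\|_{a,2}^2.
\]
\end{lemma}

\begin{proof}
By the martingale representation theorem, $r(t,\cdot,w)$ is an It\^o integral with respect to $W(w)$, and $r(t,\cdot,w')$ is one with respect to $W(w')$. By \eqref{covariation}, the Cauchy--Schwarz inequality and the It\^o isometry,
\[
\big|\E\<r(t,\cdot,w),r(t,\cdot,w')\>_{H^2}\big|\leq|c_\theta(w-w')|\,\Sigma(w)\Sigma(w').
\]
By Parseval's identity, $\int_{|z|\leq A}|c_\theta|\,\d z\leq C_A\big(\sum_k\theta_k^4\big)^{1/2}\leq C_A\|\theta\|_{\ell^\infty}$. Young's convolution inequality completes the proof.
\end{proof}

Combining the two lemmas and using homogeneity, we obtain the following. If $g$ has the majorant $G$ and $r$ is as in Lemma \ref{lem-decor}, then
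\begin{equation}\label{key}
\E\int_0^T\big(\|Q^+(g,r)\|_a+\|g\,Lr\|_a\big)\,\d t\leq\omega\big(\|\theta\|_{\ell^\infty}\big)\,\|\<v\>G\|_a\,\|\Sigma\|_a.
\end{equation}
Here the function $\omega$ depends only on $a,T,B$, and $\omega(\delta)\to0$ as $\delta\to0$. No independence between $g$ and $r$ is required.

We now show that the solution reaches any neighbourhood of $M$ with high probability.

\begin{proposition}\label{prop-enter}
Assume (H1)--(H3), and let $a$ be as in Theorem \ref{thm-limit}. For all $\eta,\eps\in(0,1)$ there are $T,C,\delta>0$ such that, if $\|\theta\|_{\ell^\infty}\leq\delta$ and $f_0\in\mathcal K$, then
\[
\P\Big(\tau>T,\quad\sup_{t\leq T}\|f(t)\|_{a/4}\leq C,\quad\|f(T)-M\|_{a/4}\leq\eta\Big)\geq1-\eps.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (a linear approximation). Let $F$ be the solution of \eqref{VBE}, and define $f^\sharp$ by
\begin{equation}\label{sharp}
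f^\sharp(t)=U_{t,0}f_0+\int_0^tU_{t,s}\big(Q^+(F,F)-f^\sharp LF\big)(s)\,\d s.
\end{equation}
For each $v$ this is a linear equation in $H^2(\T^3)$, and its solution depends only on the path $W(v)$. By \eqref{majorant}, Theorem \ref{thm-limit} and Gronwall's inequality, $f^\sharp$ has on $[0,T]$ the majorant
\[
\Sigma_T=e^{CT\<v\>}\Big([f_0]+\int_0^T[Q^+(F,F)(s)]\,\d s\Big),\qquad\text{and}\qquad\|\<v\>\Sigma_T\|_{a/2}\leq C_T.
\]
The operator $U_{t,s}$ is independent of $f^\sharp(s)$ and has expectation $P_{t-s}$. So $\E f^\sharp$ solves \eqref{sharp} with $P_{t-s}$ in place of $U_{t,s}$. The function $F$ solves the same linear equation, and therefore $\E f^\sharp=F$. Thus $r=f^\sharp-F$ satisfies the assumptions of Lemma \ref{lem-decor}, with the majorant $2\Sigma_T$.

\textbf{Step 2} (choice of $T$). Since $Q^+(M,M)=\lambda M$, the difference $y=f^\sharp-M$ solves the transport equation with right-hand side
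\[
-\lambda y-y\,L(F-M)+\Gamma,\qquad\Gamma=Q^+(F+M,F-M)-M\,L(F-M).
\]
By Theorem \ref{thm-limit}, \eqref{L1-gain} and \eqref{L2-gain}, $\|\Gamma(t)\|_a\to0$ as $t\to\infty$, uniformly on $\mathcal K$. By \eqref{majorant} there is $T_1$ such that, for $t\geq T_1$, multiplication by $L(F-M)(t,\cdot,v)$ has norm at most $\lambda(v)/2$ on $H^2$. Hence
\[
[y(t)]\leq e^{-c_0(t-T_1)/2}(\Sigma_{T_1}+M)+\int_{T_1}^te^{-c_0(t-s)/2}[\Gamma(s)]\,\d s,\qquad t\geq T_1.
\]
We can therefore fix $T$, independent of $\theta$ and $f_0$, such that $\|f^\sharp(T)-M\|_{a/2}\leq\eta/2$ almost surely.

\textbf{Step 3} (choice of $\delta$). Equation \eqref{sharp} has the form required in Lemma \ref{lem-local}(ii), with
\[
\mathcal E=Q^+(f^\sharp+F,r)-f^\sharp Lr.
\]
By Step 1 and \eqref{key},
\[
\E\int_0^T\|\mathcal E\|_{a/2}\,\d t\leq C_T'\,\omega\big(\|\theta\|_{\ell^\infty}\big).
\]
Now use Markov's inequality, and Lemma \ref{lem-local}(ii) with $a/2$ in place of $a$. If $\delta$ is small, then with probability at least $1-\eps$ the solution $f$ exists on $[0,T]$ and $\sup_t\|f-f^\sharp\|_{a/4}\leq\eta/2$.
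\end{proof}

It remains to continue the solution for all times. On rare time intervals the noise will fail to mix, so we prove a contraction in expectation.

\begin{proposition}\label{prop-contract}
Assume (H1), and let $a,\nu>0$. There are $T_0,\eta_0,\delta,C>0$ such that the following holds when $\|\theta\|_{\ell^\infty}\leq\delta$. If $\Pi h_0=0$ and $\|h_0\|_a\leq\eta_0$, then the solution $f=M+h$ of \eqref{SBE} with datum $M+h_0$ exists on $[0,T_0]$, and
\[
\sup_{t\leq T_0}\|h(t)\|_a\leq C\|h_0\|_a\quad\text{a.s.},\qquad\E\|h(T_0)\|_a\leq\tfrac12\|h_0\|_a.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1} (a linear approximation). Write $\tilde U_{t,s}=e^{-\lambda(t-s)}U_{t,s}$, and set
\[
h^\flat(t)=S(t)h_0,\qquad h^\sharp(t)=\tilde U_{t,0}h_0+\int_0^t\tilde U_{t,s}Kh^\flat(s)\,\d s.
\]
By Lemma \ref{lem-linear} and the bound $\lambda\geq c_0$, we can fix $T_0$ such that $\|h^\sharp(T_0)\|_a\leq\frac14\|h_0\|_a$ almost surely. Clearly $\E h^\sharp=h^\flat$. So $r=h^\sharp-h^\flat$ satisfies the assumptions of Lemma \ref{lem-decor}, with the majorant $2[h_0]+2\int_0^{T_0}[Kh^\flat]\,\d s$. Applying \eqref{key} with $g=M$ gives
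\begin{equation}\label{Kr}
\E\int_0^{T_0}\|Kr\|_a\,\d t\lesssim\omega\big(\|\theta\|_{\ell^\infty}\big)\|h_0\|_a.
\end{equation}

\textbf{Step 2} (pathwise existence). The equation for $h$ is
\[
h(t)=\tilde U_{t,0}h_0+\int_0^t\tilde U_{t,s}\big(Kh+Q(h,h)\big)(s)\,\d s.
\]
We solve it in the norm $\|h\|_*=\big\|\sup_{t\leq T_0}e^{-\Lambda t}[h(t)]\big\|_a$, in which the supremum is taken for each $v$ separately. By \eqref{majorant} and the boundedness of $Q^+$, the linear integral term has norm at most $\frac12\|h\|_*$ if the constant $\Lambda$ is large. Since $\<v\>^\gamma\int_0^te^{-\lambda(v)(t-s)}\,\d s\leq1/c_0$, we also have
\[
\Big\|\int_0^t\tilde U_{t,s}Q(h_1,h_2)(s)\,\d s\Big\|_*\lesssim\|h_1\|_*\|h_2\|_*.
\]
For small $\eta_0$, the contraction principle gives a solution with $\|h\|_*\leq4\|h_0\|_a$. The constants are deterministic and do not depend on $\theta$.

\textbf{Step 3} (comparison). We have
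\[
(h-h^\sharp)(t)=\int_0^t\tilde U_{t,s}\big(K(h-h^\sharp)+Kr+Q(h,h)\big)(s)\,\d s.
\]
By Step 2 and Gronwall's inequality,
\[
\|h(T_0)\|_a\leq\tfrac14\|h_0\|_a+C\|h_0\|_a^2+C\int_0^{T_0}\|Kr\|_a\,\d t.
\]
Take expectations, use \eqref{Kr}, and choose $\eta_0$ and $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $a$ be one quarter of the exponent in Theorem \ref{thm-limit}, and take $T_0$ and $\eta_0\leq1$ from Proposition \ref{prop-contract}. We may assume $\eps<1$. Apply Proposition \ref{prop-enter} with $\eta=\eps\eta_0/2$ and with $\eps/2$ in place of $\eps$. Let $\Omega_0$ be the event that it provides, and let $\delta$ be the smaller of the two thresholds for $\|\theta\|_{\ell^\infty}$.

On $\Omega_0$ define
\[
Y_n=2^n\|f(T+nT_0)-M\|_a,\qquad N=\inf\{n\geq0:Y_n>\eta_0\}.
\]
The conservation laws give $\Pi(f-M)=0$, and $W$ has stationary independent increments. Hence, for $n<N$, we can apply Proposition \ref{prop-contract} conditionally on the past at time $T+nT_0$. It follows that $Y_{n\wedge N}$ is well defined, and that $\mathbf 1_{\Omega_0}Y_{n\wedge N}$ is a nonnegative supermartingale. By the maximal inequality,
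\[
\P\big(\Omega_0\cap\{N<\infty\}\big)\leq\eta/\eta_0=\eps/2.
\]
So the event $\Omega_0\cap\{N=\infty\}$ has probability at least $1-\eps$. On this event $\tau=\infty$ and $\|f(T+nT_0)-M\|_a\leq2^{-n}\eta_0$ for all $n$. The pathwise bounds in Propositions \ref{prop-enter} and \ref{prop-contract} cover the intermediate times. This proves the theorem with $c=(\log2)/T_0$.
\end{proof}

\section{Appendix -- A result without noise}

We now take
\[
(U_{t,s}g)(x,v)=g(x-\kappa(t-s)v,v),
\]
with $\kappa$ large. The spatial average will take the place of the expectation. Lemma \ref{lem-average} applies in particular to deterministic processes, so we only need a substitute for Lemma \ref{lem-decor}. It is an elementary form of velocity averaging, compare \cite{GLPS}.

\begin{lemma}\label{lem-phase}
Let $r(t)=\chi(t,v)\,U_{t,0}r_0$, where $\bar r_0=0$ and $\chi$ takes values in $[0,1]$ and is nonincreasing in $t$. Then
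\[
\mathcal C_A(r)\leq C_{A,T}\,\kappa^{-1/2}\|r_0\|_{a,2}^2.
\]
\end{lemma}

\begin{proof}
Let $\Sigma_\ell(w)$ be the $H^2$ norm of the $\ell$-th Fourier mode of $r_0(\cdot,w)$, so that $\sum_{\ell\neq0}\Sigma_\ell^2=[r_0]^2$. By Parseval's identity,
\begin{align*}
&\Big|\int_0^T\<r(t,\cdot,w),r(t,\cdot,w')\>_{H^2}\,\d t\Big|\\
&\qquad\leq\sum_{\ell\neq0}\Sigma_\ell(w)\Sigma_\ell(w')\,\Big|\int_0^T\chi(t,w)\chi(t,w')\,e^{-2\pi{\rm i}\kappa t\,\ell\cdot(w-w')}\,\d t\Big|.
\end{align*}
The amplitude in the last integral is monotone in $t$. By the second mean value theorem, this integral is
\[
\lesssim\min\big\{T,(\kappa|\ell\cdot(w-w')|)^{-1}\big\}\leq T^{1/2}\big(\kappa|\ell\cdot(w-w')|\big)^{-1/2}.
\]
Moreover $\int_{|z|\leq A}|\ell\cdot z|^{-1/2}\,\d z\leq C_A$ for all $\ell\neq0$. Apply Young's convolution inequality for each $\ell$, and sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-knudsen}]
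By Lemmas \ref{lem-average} and \ref{lem-phase}, estimate \eqref{key} holds for every $r$ as in Lemma \ref{lem-phase}, with $\Sigma=[r_0]$ and with $\kappa^{-1/2}$ in place of $\|\theta\|_{\ell^\infty}$. Fix an auxiliary $\nu$ satisfying (H3). We make one change in each of the two propositions of Section \ref{sec-main}.

In Proposition \ref{prop-enter}, let $F$ be the solution of \eqref{VBE} with datum $\bar f_0\in\mathcal K$. By uniqueness it does not depend on $x$, so it solves the spatially homogeneous Boltzmann equation. Define $f^\sharp$ by \eqref{sharp}, with the datum $f_0$. Then
\[
r(t)=f^\sharp(t)-F(t)=\exp\Big(-\int_0^tLF(s,v)\,\d s\Big)U_{t,0}(f_0-\bar f_0),
\]
which has the form required in Lemma \ref{lem-phase}. The function $\Sigma_T$ is still a majorant of $f^\sharp$, and hence of its spatial average $F$. Steps 2 and 3 are unchanged. Thus, for every $\eta>0$, there is $T$ such that for all large $\kappa$ the solution of \eqref{KBE} exists and is bounded on $[0,T]$, and satisfies $\|f(T)-M\|_a\leq\eta$. This is uniform on $\mathcal K$, and $a$ is the exponent of Theorem \ref{thm-main}.

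In Proposition \ref{prop-contract}, take $h^\flat(t)=S(t)\bar h_0$, which does not depend on $x$, and keep the formula for $h^\sharp$. Then
\[
r(t)=h^\sharp(t)-h^\flat(t)=e^{-\lambda t}\,U_{t,0}(h_0-\bar h_0),
\]
and Lemma \ref{lem-phase} applies again. The rest of the proof is unchanged. For large $\kappa$, it gives $\|h(T_0)\|_a\leq\frac12\|h_0\|_a$ and $\sup_{t\leq T_0}\|h(t)\|_a\leq C\|h_0\|_a$ whenever $\Pi h_0=0$ and $\|h_0\|_a\leq\eta_0$.

We take $\eta=\eta_0$ and iterate this contraction from time $T$ onwards.
\end{proof}

\end{document}
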